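\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.3in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
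\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\lra}{\longrightarrow}

\title[Stabilisation maps in all degrees]{Stabilisation maps in all degrees for general linear groups of number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every degree, the rank of the stabilisation map on the rational homology of the general linear groups of any number ring: a class which dies in the limit dies after one step. We also show that these groups satisfy rational homological stability of slope $2$, and that this slope is optimal for every number ring.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a number ring, that is, the ring of integers of a number field $F$. Borel computed the rational homology of $\GL_\infty(R)$ \cite{Bor}. What this says about an individual group $\GL_n(R)$ is governed by the \emph{stabilisation maps}
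\[H_d(\GL_{n-1}(R);\Bbbk) \lra H_d(\GL_n(R);\Bbbk).\]
Stability has \emph{slope} $\alpha$ if these are isomorphisms for $d \leq \alpha n-c$, with $c$ a constant. Van der Kallen obtained slope $\frac12$ for $\Bbbk=\Z$ \cite{vdK}, and Li--Sun obtained slope $1$ for $\Bbbk=\Q$ \cite{LiSun}. For the integers, the Gaussian integers and the Eisenstein integers, Kupers--Miller--Patzt showed that $H_d(\GL_n(R),\GL_{n-1}(R);\Z[\frac12])=0$ for $d<n$ \cite[Theorem A]{KMP}. Bernard--Miller--Sroka extended this to a class of rings containing all Euclidean domains \cite{BMS}.

Our first result describes the rational stabilisation maps with no restriction on the degree or on the number ring. Suppose $F$ has $r_1$ real and $r_2$ complex places. Let $I_n$ be the complex exterior algebra with $r_1+r_2-1$ generators of weight $1$ and, for $2 \leq i \leq n$, with $r_1+r_2$ or $r_2$ generators of weight $i$ according as $i$ is odd or even. A generator of weight $i$ has degree $2i-1$. Put $s=2$ if $r_1>0$ and $n$ is even, and $s=1$ otherwise. If $n>s$, let $\omega_n \in I_n$ be the product of all generators of weight $>n-s$. If $n=s$, let $\omega_n=0$.

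\begin{atheorem}\label{thm:all}
Let $R$ be a number ring. For all $n \geq 1$ and all $d \geq 0$, the maps
\[H_d(\GL_n(R);\Q) \lra H_d(\GL_{n+1}(R);\Q) \quad\text{and}\quad H_d(\GL_n(R);\Q) \lra H_d(\GL_\infty(R);\Q)\]
have the same kernel. Their rank is the dimension of the degree $d$ part of $I_n/(\omega_n)$.
\end{atheorem}

So once a class has been stabilised, no further stabilisation can kill it. For $R=\Z$ the rank is the coefficient of $t^d$ in $\prod_{1 \leq k \leq (n-3)/2}(1+t^{4k+1})$. For the Gaussian and Eisenstein integers it is the coefficient of $t^d$ in $\prod_{2 \leq i \leq n-1}(1+t^{2i-1})$.

We next find the range in which these maps are isomorphisms. Set
\[c(R) = \begin{cases} 6 & \text{if $R=\Z$,}\\ 4 & \text{if $R$ is the Gaussian or Eisenstein integers,}\\ 5 & \text{if $F$ is any other imaginary quadratic field,}\\ 3 & \text{if $r_1+r_2 \geq 2$.}\end{cases}\]

\begin{atheorem}\label{thm:slope}
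Let $R$ be a number ring. Then
\[H_d(\GL_n(R),\GL_{n-1}(R);\Q)=0 \qquad \text{for } d<2n-c(R).\]
\end{atheorem}

For the Gaussian and Eisenstein integers we locate the first non-zero relative group in each rank $n \geq 5$. Let $\nu_k$ be the number of cuspidal Bianchi eigenforms of weight $k$ and level one (see Section \ref{sec:gauss}).

\begin{atheorem}\label{thm:exact}
Let $R$ be the Gaussian or Eisenstein integers, $w=|R^\times|$, and $n \geq 5$. Then
\[\dim H_{2n-4}(\GL_n(R),\GL_{n-1}(R);\Q) = \begin{cases} \nu_{n-1}+1 & \text{if } n \equiv 2 \bmod w,\\ \nu_{n-1} & \text{otherwise,}\end{cases}\]
and $H_{2n-3}(\GL_n(R),\GL_{n-1}(R);\Q) \neq 0$.
\end{atheorem}

In Section \ref{sec:optimal} we show that the slope in Theorem \ref{thm:slope} is optimal for every number ring, and that $c(R)$ is optimal for the three rings of \cite[Theorem A]{KMP}. We also explain why slope $2$ is false for $\GL_n(\Z)$ with $\Z[\frac1N]$-coefficients, for every $N$. We do not determine the best range with such coefficients.

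\subsection*{Twisted coefficients}
Fix an embedding $F \subset \C$, and let $V(\lambda)_n$ be the Schur functor of a partition $\lambda$ applied to $\C^n$. For their three rings and $\lambda$ non-empty, Kupers--Miller--Patzt show that $H_d(\GL_n(R);V(\lambda)_n)=0$ for $d<n-|\lambda|$ \cite[Section 7]{KMP}. Theorems \ref{thm:all} and \ref{thm:slope} both have twisted analogues.

\begin{atheorem}\label{thm:twisted}
Let $R$ be a number ring and $\lambda$ a non-empty partition. Then
\[H_d(\GL_{n-1}(R);V(\lambda)_{n-1}) \lra H_d(\GL_n(R);V(\lambda)_n)\]
is zero for all $n$ and $d$. If $\lambda$ has at most $n-2$ rows, the target vanishes for $d<2n-6$.
\end{atheorem}

\subsection*{Methods and related work}
Whether their theorem has an automorphic proof is asked by Kupers--Miller--Patzt in \cite[Section 5.3]{KMP}. Our proofs are of this kind, and rest on two theorems of Franke \cite{Fr98,Fr08}.

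Theorem \ref{thm:all} comes from the fact that $\GL_n$ lies in two opposite parabolic subgroups of $\GL_{n+1}$. This forces every restricted cohomology class to be invariant under $\GL_n(F)$. In the stable range, invariance of this type was studied by Calegari--Emerton \cite{CE}. We then identify the invariant classes using the complex of \cite{Fr08}. Franke computed the cohomology of that complex for $\SL_n$ over $\Q$ and over imaginary quadratic fields, so the kernel of the Borel map in these cases is due to him. For $R=\Z$ see also \cite{Brown}, and see \cite{BCGP} for a tensor algebra like the one in Lemma \ref{lem:generation}.

The range in Theorem \ref{thm:slope} comes from estimating degrees in Franke's filtration, which is the method of Li--Sun \cite{LiSun}. When $r_1+r_2 \geq 2$, adding up local bounds of the kind they use is enough. In the remaining cases we need a parity argument at level one. This argument fails for $\SL_n(\Z)$, which has unstable classes in degree $n-1$ \cite{Fr08,GG}. Deng uses a similar count of infinitesimal characters, together with \cite{CL}, to prove vanishing near the top degree \cite{Deng}.

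\tableofcontents

\section{Invariant forms and automorphic forms}

In this section we fix notation and state the results of Franke that we use. Cohomology has complex coefficients unless others are given. We write $\A$ and $\A_f$ for the adeles and finite adeles of $F$.

\subsection{Invariant forms}\label{sec:forms}
Let $G_n \subset \GL_n(F \otimes \R)$ be the subgroup on which $|N_{F/\Q}\det|=1$, with Lie algebra $\fg_n$ and standard maximal compact subgroup $K_n = \mathrm{O}(n)^{r_1} \times \mathrm{U}(n)^{r_2}$. Let
\[Y_n = G_n/K_n = \GL_n(F \otimes \R)/\R_{>0}K_n.\]
The following facts are classical; see \cite[Section 10]{Bor}.

The algebra $H^*(\fg_n,K_n;\C)$ of invariant forms on $Y_n$ is $I_n$. The generators of weight $i$ are the forms $\mathrm{tr}((h_v^{-1}dh_v)^{2i-1})$, where $h_v$ is the positive definite matrix at the archimedean place $v$, and $i$ is odd if $v$ is real. There is one linear relation among these in weight $1$. On block diagonal matrices a generator $x$ restricts to $x \otimes 1+1 \otimes x$. The restriction $I_n \to I_m$ for $1 \leq m<n$ is the quotient by the generators of weight $>m$. Regarding an invariant form as a cohomology class gives the \emph{Borel map} $I_n \to H^*(\GL_n(R))$, which commutes with restriction.

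Let $\epsilon$ be the product of the characters $\mathrm{sgn}\circ\det$ at a non-empty set $T$ of real places. Then $H^*(\fg_n,K_n;\epsilon)$ is zero for odd $n$. For even $n$ it is a free $I_n$-module on the product $\eu_n$ of the Euler forms at the places in $T$, which has degree $n|T|$. For even $a$ and $b$, the form $\eu_{a+b}$ restricts to $\eu_a \otimes \eu_b$. When $T$ is empty we put $\eu_n=1$.

For a compact open subgroup $K_f \subset \GL_n(\A_f)$ let
\[X_n(K_f) = \GL_n(F) \backslash \big(Y_n \times \GL_n(\A_f)/K_f\big), \qquad X_n = X_n(\GL_n(\widehat R)).\]
The components of $X_n$ are indexed by the class group, and one of them is $\GL_n(R)\backslash Y_n$.

\subsection{Franke's complex}\label{sec:complex}
Fix $n$. Take $T$ to be the set of all real places if $n$ is even, and empty if $n$ is odd. Then $\epsilon$ is the orientation character of $Y_n$. Using this same $T$ in all ranks $m \geq 1$, put
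\[C_m = H^*(\fg_m,K_m;\epsilon) = \begin{cases} \eu_m \cdot I_m & \text{if } s \mid m,\\ 0 & \text{otherwise.}\end{cases}\]
Taking the top degree part of the product is a perfect pairing between $I_n$ and $C_n$. By Poincar\'e duality, the $\GL_n(\A_f)$-modules
\[\cH = \operatorname*{colim}_{K_f} H^*(X_n(K_f)) \qquad\text{and}\qquad \cH_c = \operatorname*{colim}_{K_f} H^*_c(X_n(K_f);\epsilon)\]
are smooth duals of each other. Let $\cH_c^{\mathrm{triv}} \subset \cH_c$ be the direct summand on which the spherical Hecke operators at almost all places have the generalised eigenvalues of the trivial representation.

For a composition $(n_1,\ldots,n_r)$ of $n$, with block upper triangular parabolic subgroup $P$, let $\cF_{n_1,\ldots,n_r}$ be the space of locally constant functions on $P(\A_f)\backslash\GL_n(\A_f)$. Define a cochain complex by
\[\cK^r = \bigoplus_{n_1+\cdots+n_r=n} \cF_{n_1,\ldots,n_r} \otimes C_{n_1} \otimes \cdots \otimes C_{n_r}.\]
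The differential is the sum, with sign $(-1)^i$, over all ways to split the $i$th part in two. Each term pulls back functions and restricts forms. Note that $\cK^1=C_n$. The following is the main result of \cite[Section 3]{Fr08} for the group $\mathrm{Res}_{F/\Q}\GL_n$, after passing to the $\epsilon$-isotypic part for $\pi_0(K_n)$.

\begin{theorem}[Franke]\label{thm:complex}
There is a $\GL_n(\A_f)$-equivariant isomorphism $\cH_c^{\mathrm{triv}} \cong H^*(\cK)$, under which forms of degree $q$ in $\cK^r$ contribute to degree $q+r-1$. Up to non-zero scalars, the transpose of the Borel map $I_n \to \cH$ is induced by the projection $\cK \to \cK^1=C_n \cong I_n^\vee$.
\end{theorem}

\subsection{Franke's filtration}
Let $E=\bigotimes_{\tau\colon F \to \C} E_\tau$ be an irreducible algebraic representation of $\GL_n(F)$, with highest weights $\lambda^\tau_1 \geq \cdots \geq \lambda^\tau_n$. The infinitesimal character of $E^\vee$ at $\tau$ is the set
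\[S^\tau = \{x^\tau_1< \cdots <x^\tau_n\}, \qquad x_t^\tau = t-\tfrac{n+1}{2}-\lambda^\tau_t.\]
A \emph{string} is a set of the form $\{x,x+1,\ldots,x+k-1\}$.

\begin{definition}
A \emph{block} of rank $m$ and exponent $e \in \R$ is a representation $\Pi^u \otimes |{\det}|^e$, where $\Pi^u$ is a unitary discrete automorphic representation of $\GL_m(\A)$ which is unramified at all finite places.
\end{definition}

By M\oe glin--Waldspurger \cite{MW}, the discrete spectrum has multiplicity one, and $\Pi^u$ is the Langlands quotient of $\pi|{\det}|^{(b-1)/2} \times \cdots \times \pi|{\det}|^{(1-b)/2}$ for a unitary cuspidal representation $\pi$ of $\GL_a(\A)$, with $m=ab$. We call $(a,b)$ the \emph{type} of the block. Blocks with $a=1$ have the form $\chi \circ \det$, and we call them \emph{characters}. Their infinitesimal characters are strings.

\begin{definition}
A \emph{datum} for $E$ is an unordered collection $\Pi=\{\Pi_1,\ldots,\Pi_r\}$ of blocks whose infinitesimal characters $S_1^\tau,\ldots,S_r^\tau$ partition $S^\tau$ for every $\tau$. We write $n_i$ and $e_i$ for the rank and exponent of $\Pi_i$, and choose a numbering with $e_1 \geq \cdots \geq e_r$. An \emph{inversion} at $\tau$ is a pair $(x,y) \in S_i^\tau \times S_j^\tau$ with $i<j$ and $x>y$. The total number of inversions is denoted $\ell$. The datum is \emph{unitary} if all $e_i$ are equal, and \emph{trivial} if it is a single character.
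\end{definition}

Let $M(\Pi)$ be the space of $\GL_n(\widehat R)$-fixed vectors in the normalised parabolic induction of $(\Pi_1 \boxtimes \cdots \boxtimes \Pi_r) \otimes \C[\mathfrak a]$. Here $\mathfrak a \cong \R^{r-1}$ is the Lie algebra of the split centre of the Levi subgroup modulo scalars, and it acts on polynomials by translation.

\begin{theorem}[Franke]\label{thm:filtration}
There is a space $\cA$ of automorphic forms of level one with the following properties, all compatible with Hecke operators.
\begin{enumerate}[(i)]
\item $H^*(X_n;E) \cong H^*(\fg_n,K_n;\cA \otimes E)$.
\item $\cA$ has a finite filtration by $(\fg_n,K_n)$-submodules with associated graded $\bigoplus_\Pi M(\Pi)$. Its bottom step is the sum over the unitary data, in which those with $r=1$ are the square-integrable forms.
\item There is an isomorphism
\[H^{*+\ell}(\fg_n,K_n;M(\Pi) \otimes E) \cong \bigotimes_{i=1}^r H^*(\fg_{n_i},K_{n_i};\Pi_{i,\infty} \otimes E_i).\]
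Here $E_i$ is irreducible, and its highest weight at $\tau$ consists of the numbers $\lambda_t^\tau+t'-t$ for $x^\tau_t \in S_i^\tau$. The index $t'$ is the position of $x_t^\tau$ when $S_1^\tau,\ldots,S_r^\tau$ are listed in turn, each in increasing order.
\end{enumerate}
\end{theorem}

These are Theorems 18, 14 and 19 of \cite{Fr98}. Franke writes the graded pieces as colimits over groupoids whose morphisms permute blocks. Distinct blocks of a datum have distinct infinitesimal characters, so there are no non-trivial automorphisms and the colimits are the sums above. Part (iii) is the usual computation by Kostant's theorem \cite[III.3.3]{BW}, in which $\C[\mathfrak a]$ removes the cohomology of $\mathfrak a$. Observe that $t'-t$ has the parity of the number of inversions involving $x^\tau_t$.

\section{Proof of Theorem \ref{thm:all}}

We show that restricted classes are invariant under $\GL_n(F)$, and then that invariant classes come from invariant forms.

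\subsection{Restriction factors through coinvariants}
For an algebraic representation $E$ let
\[\widetilde H_n(E) = \operatorname*{colim}_\Gamma H^*(\Gamma;E),\]
where $\Gamma$ runs over the congruence subgroups of $\GL_n(F)$. The group $\GL_n(F)$ acts on this by conjugation. By transfer, $H^*(\Gamma;E)=\widetilde H_n(E)^\Gamma$.

\begin{proposition}\label{prop:restriction}
Let $n \geq 1$, let $E$ be an algebraic representation of $\GL_{n+1}(F)$, and let $\rho \colon \widetilde H_{n+1}(E) \to \widetilde H_n(E)$ be the restriction map. Then $\rho(gz)=\rho(z)$ for all $g \in \SL_{n+1}(F)$ and all $z$. If $E=\C$, then $\GL_n(F)$ acts trivially on the image of $\rho$.
\end{proposition}

\begin{proof}
Let $N \cong F^n$ be the group of matrices $\begin{bsmallmatrix} \mathrm{id}_n & * \\ 0 & 1\end{bsmallmatrix}$. A principal congruence subgroup of $\GL_{n+1}(F)$ meets $\GL_n(F) \ltimes N$ in a group $\Gamma \ltimes L$, with $L$ a lattice in $N$. So $\rho$ factors as
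\[\widetilde H_{n+1}(E) \lra \operatorname{colim} H^*(\Gamma \ltimes L;E) \lra \widetilde H_n(E),\]
and the first map is $N$-equivariant.

The restriction $H^*(N;\C) \to H^*(L;\C)$ is an isomorphism since $N=L \otimes \Q$. As $N$ acts unipotently on $E$, the five lemma gives the same with coefficients in $E$. By the Hochschild--Serre spectral sequence, every class in $H^*(\Gamma \ltimes L;E)$ then extends to $\Gamma \ltimes N$. On this larger group $N$ acts by inner automorphisms. Hence $N$ acts trivially on the middle term, and $\rho \circ g=\rho$ for $g \in N$.

The same argument applies to the transposed group $N^{\mathrm t}$. The elements $g$ with $\rho \circ g=\rho$ form a subgroup, and $N$ and $N^{\mathrm t}$ generate $\SL_{n+1}(F)$. This proves the first claim.

Now let $E=\C$. Scalar matrices act trivially on $\widetilde H_{n+1}(\C)$, so $\rho \circ g=\rho$ whenever $\det g$ is an $(n+1)$st power. Let $g \in \GL_n(F)$ have determinant $u$. Then $ug \in \GL_n(F)$ has determinant $u^{n+1}$, so it fixes the image of the $\GL_n(F)$-equivariant map $\rho$. But $g$ and $ug$ act in the same way on $\widetilde H_n(\C)$.
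\end{proof}

\subsection{A generating set for the cobar cohomology}
We keep the notation of Section \ref{sec:complex}. Let $\Omega=\bigoplus_m \Omega_m$ be the cobar complex of the coalgebra $\bigoplus_{m \geq 1} C_m$. Thus $\Omega_m$ is the sum of the spaces $C_{m_1} \otimes \cdots \otimes C_{m_r}$ over all compositions of $m$, and we call $r$ the \emph{length}. Concatenation makes $\Omega$ a differential graded algebra. Since $\GL_n(\widehat R)$ acts transitively on each adelic flag variety, $\Omega_n$ is the subcomplex of $\GL_n(\widehat R)$-fixed vectors in $\cK$.

\begin{lemma}\label{lem:generation}
The algebra $H^*(\Omega)$ is generated by classes of length $1$. The space $P_n \subset C_n$ of cocycles of length $1$ is $\eu_n \cdot \ker(I_n \to I_{n-s})$ if $n>s$, and is $C_n$ if $n=s$.
\end{lemma}

\begin{proof}
We have $H^*(\Omega)=\Ext_A(\C,\C)$ for the dual algebra $A=\C \oplus \bigoplus_m C_m^\vee$, graded by rank. Each $I_m$ is a Hopf algebra with primitive generators, so the duals $L_m=I_m^\vee$ form an increasing sequence of algebras with union $L_\infty$. By the restriction formulas of Section \ref{sec:forms},
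\[A = \C \oplus \bigoplus_{k \geq 1} L_{sk}\,\sigma^k \ \subset\ L_\infty[\sigma].\]
Here $\sigma$ is a central non-zero-divisor of rank $s$, and it is indecomposable. For $a,b \geq 1$ we have $L_{sa}L_{sb} \subset L_{s\max(a,b)} \subset L_{s(a+b-1)}$. So the augmentation ideal satisfies $A_+^2=\sigma A_+$. As $P_n$ is the annihilator of $A_+^2$, this gives the second claim.

It also shows that the augmentation ideal of $B=A/\sigma A$ has square zero. Hence $\Ext_B(\C,\C)$ is the tensor algebra on $\Ext^1_B(\C,\C)$. The complex $B \otimes^{\mathbb L}_A \C$ has homology $\C$ in degrees $0$ and $1$ and no other. Applying $\mathrm{RHom}_B(-,\C)$ gives a long exact sequence of $\Ext_B(\C,\C)$-modules
\[\cdots \lra \Ext^i_B(\C,\C) \lra \Ext^i_A(\C,\C) \lra \Ext_B^{i-1}(\C,\C) \lra \Ext^{i+1}_B(\C,\C) \lra \cdots.\]
For $i=1$ the first map is not onto, because $\sigma$ is indecomposable. So some $t \in \Ext_A^1(\C,\C)$ maps to $1 \in \Ext^0_B(\C,\C)$. It follows that $1$ and $t$ generate $\Ext_A(\C,\C)$ as an $\Ext_B(\C,\C)$-module, which proves the first claim.
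\end{proof}

\begin{example}
For $R=\Z$ and $n=6$, the proof gives the basis $\eu_6x_5x_9$, $\eu_6x_9$, $\eu_4x_5 \otimes \eu_2$ of $H^*(\Omega_6)$, where $x_j$ is the generator of degree $j$. These have degrees $20$, $15$ and $12$. As $\dim Y_6=20$, they are dual to classes in $H^*(\GL_6(\Z))$ of degrees $0$, $5$ and $8$, in agreement with \cite{EVGS}.
\end{example}

\subsection{Invariant classes}

\begin{proposition}\label{prop:invariants}
The Borel map induces an isomorphism $I_n/(\omega_n) \cong \widetilde H_n(\C)^{\GL_n(F)}$.
\end{proposition}

\begin{proof}
Decomposing $X_n(K_f)$ into components identifies $\cH$ with the space of smooth $\GL_n(F)$-equivariant functions $\GL_n(\A_f) \to \widetilde H_n(\C)$. So $\widetilde H_n(\C)^{\GL_n(F)} = \cH^{\GL_n(\A_f)}$, which is the space of invariant functionals on $\cH_c$. Such a functional vanishes on all generalised Hecke eigenspaces other than $\cH_c^{\mathrm{triv}}$. By Theorem \ref{thm:complex}, we must therefore find the invariant functionals $\phi$ on $H^*(\cK)$. Averaging over $\GL_n(\widehat R)$ shows that $\phi$ is determined by its restriction to $H^*(\Omega_n)$.

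We claim that $\phi$ vanishes on products. Let $z \in \Omega_a$ and $z' \in \Omega_b$ be cocycles, with $a,b \geq 1$ and $a+b=n$. Every composition occurring in $zz'$ refines $(a,b)$. So for each $f \in \cF_{a,b}$ there is an element $f \otimes zz' \in \cK$, and it is a cocycle. Then $f \mapsto \phi(f \otimes zz')$ is a $\GL_n(\A_f)$-invariant functional on $\cF_{a,b}$. By averaging again, it is $\phi(zz')$ times integration against the $\GL_n(\widehat R)$-invariant probability measure on the Grassmannian. This measure is not $\GL_n(\A_f)$-invariant: at any finite place, a diagonal matrix carries a ball in the big cell onto a strictly smaller ball. Hence $\phi(zz')=0$.

By Lemma \ref{lem:generation}, $\phi$ is now determined by its restriction to $P_n$. By Theorem \ref{thm:complex}, the functional coming from $x \in I_n$ restricts to the pairing with $x$, and every functional on $P_n$ is of this form. So the Borel map is onto the invariants, and its kernel is the annihilator of $P_n$. This is zero if $n=s$. If $n>s$, a monomial in $I_n$ annihilates $P_n$ exactly when the complementary monomial contains no generator of weight $>n-s$, that is, when it is divisible by $\omega_n$.
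\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $m>n$. The image of $H^*(\GL_m(R)) \to H^*(\GL_n(R))$ contains the image of the Borel map, since $I_m \to I_n$ is onto. It is contained in that image by Propositions \ref{prop:restriction} and \ref{prop:invariants}. So it is independent of $m$ and isomorphic to $I_n/(\omega_n)$. The theorem is the dual statement.
\end{proof}

\begin{remark}
The level played no role. The same proof shows that $H^*(\Gamma') \to H^*(\Gamma)$ has image $I_n/(\omega_n)$ for any congruence subgroups $\Gamma \subset \GL_n(F)$ and $\Gamma' \subset \GL_{n+1}(F)$ with $\Gamma \subset \Gamma'$.
\end{remark}

\section{Degree estimates}

For a datum $\Pi$, let $\delta(\Pi)$ be the lowest degree in which $H^*(\fg_n,K_n;M(\Pi) \otimes E)$ is non-zero. In this section we bound $\delta(\Pi)$ from below, so we may assume that it is finite.

\subsection{Local contributions}
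Let $v$ be an archimedean place. We recall the irreducible unitary representations of $\GL_m(F_v)$ which have non-zero relative Lie algebra cohomology for $\SL_m(F_v)$ with some finite-dimensional coefficients \cite{Enright,Speh,VZ}.
\begin{itemize}
\item If $v$ is complex, such a representation is unitarily induced from a character of $\prod_j \GL_{m_j}(\C)$. Its cohomology starts in degree $\sum_{j<j'} m_jm_{j'}$.
\item If $v$ is real, it is unitarily induced from a character of $\GL_{m_0}(\R)$, with $m_0 \geq 0$, and Speh representations of $\GL_{2m_j}(\R)$ for $j \geq 1$. Its cohomology starts in degree $\frac12\big(\binom{m+1}{2}-\binom{m_0+1}{2}-\sum_{j \geq 1} m_j^2\big)$.
\end{itemize}
Write $d_v$ for this starting degree.

\begin{lemma}\label{lem:block}
Let $\Pi_i$ be a block of type $(a,b)$ and rank $m=ab$. If $v$ is complex, then $d_v(\Pi_i)=\binom a2 b^2$. If $v$ is real and $a \geq 2$, then $d_v(\Pi_i) \geq m(m+2)/8$, with equality when $a=2$.
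\end{lemma}

\begin{proof}
By the classification, the real exponents of the Langlands parameter of $\Pi^u_{i,v}$ form a union of strings centred at $0$. Their lengths are $m_1,m_2,\ldots$ in the complex case, and $m_0,m_1,m_1,m_2,m_2,\ldots$ in the real case. They also form $a$ strings of length $b$, centred at the exponents of $\pi_v$. As $\pi_v$ is unitary and generic, its exponents lie in $(-\frac12,\frac12)$. They must also lie in $\frac12\Z$, so they vanish, and every non-zero $m_j$ equals $b$. This settles the complex case. In the real case $d_v$ is $m(m+1-b)/4$ for even $a$, and $(m+1)(m-b)/4$ for odd $a$. Now use $b \leq m/2$ and $b \leq m/3$ respectively.
\end{proof}

\begin{lemma}\label{lem:half}
For $i<j$, the numbers of inversions between $\Pi_i$ and $\Pi_j$ at $\tau$ and at $\bar\tau$ add up to at least $n_in_j$.
\end{lemma}

\begin{proof}
Unitarity of $\Pi_i^u$ gives $S_i^{\bar\tau}=2e_i-S_i^\tau$. If $(x,y) \in S_i^\tau \times S_j^\tau$ is not an inversion, then $x<y$. Since $e_i \geq e_j$, the pair $(2e_i-x,2e_j-y)$ is then an inversion at $\bar\tau$.
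\end{proof}

Let $\delta_v$ be $\sum_i d_v(\Pi_i)$ plus the number of inversions at the embeddings above $v$. Theorem \ref{thm:filtration}(iii) and the K\"unneth formula give $\delta(\Pi) \geq \sum_v \delta_v$.

The \emph{shape} of $\Pi$ is the partition $(p_1,p_2,\ldots)$ of $n$ to which each block of type $(a,b)$ contributes $a$ parts equal to $b$. By Lemmas \ref{lem:block} and \ref{lem:half},
\begin{equation}\label{eq:complex}
\delta_v \geq \sum_{i<j} p_ip_j \qquad \text{for complex } v.
\end{equation}
Let the characters in $\Pi$ have ranks $k_1,k_2,\ldots$ with sum $k$, and put $m=n-k$. Of two disjoint strings in $S^\tau$, one lies entirely above the other. So at a real place, Lemma \ref{lem:half} shows that two characters have $k_ik_j$ inversions, and that any two blocks have at least $n_in_j/2$. With Lemma \ref{lem:block} this gives
\begin{equation}\label{eq:real}
\delta_v \geq \sum_{i<j} k_ik_j+\frac{km}{2}+\frac{m(m+2)}{8} \qquad \text{for real } v.
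\end{equation}

We will use the following values of $\sum_{i<j}p_ip_j$. It is $n-1$ for the partition $(n-1,1)$, and at least $2n-4$ for the other partitions with two parts. With three or more parts it is at least $2n-3$, with equality only for $(n-2,1,1)$.

\subsection{Vanishing in low degrees}
Suppose that $F$ is imaginary quadratic, and that the strings of a character $\chi\circ\det$ are centred at $p$ and $q$ at the two embeddings. Then $\chi_\infty(z)=z^p\bar z^q$. As $\chi$ is unramified, $\chi_\infty$ is trivial on $R^\times$, so
\begin{equation}\label{eq:units}
p-q \equiv 0 \bmod |R^\times|.
\end{equation}
If the class number is one, each such pair $(p,q)$ comes from exactly one $\chi$.

Call $E$ \emph{even} if $\sum_\tau \lambda_t^\tau$ is even for some $t$ with $1<t<n$.

\begin{proposition}\label{prop:estimate}
Let $\Pi$ be a non-trivial datum for $E$.
\begin{enumerate}[(i)]
\item If $r_1+r_2 \geq 2$, then $\delta(\Pi) \geq 2n-2$.
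\item If $F$ is imaginary quadratic and $E$ is even or trivial, then $\delta(\Pi) \geq 2n-4$.
\item If $F=\Q$, then $\delta(\Pi) \geq 2n-6$ for even $E$, and $\delta(\Pi) \geq 2n-5$ for $E=\C$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) we show that each $\delta_v \geq n-1$. This is clear from \eqref{eq:complex}, and from \eqref{eq:real} when $m=0$. When $m \geq 2$, the right side of \eqref{eq:real} is at least $n-1+(m-2)(m-4)/8 \geq n-1-\frac18$, and $\delta_v$ is an integer.

In (ii) and (iii) there is nothing to prove unless $n \geq 3$, and then the trivial representation is even.

For (ii), by \eqref{eq:complex} we need only treat the shape $(n-1,1)$. Then $\Pi$ consists of two characters, and $\ell$ is $n-1$ or $2n-2$. If $\ell=n-1$, the long string omits the least element at one embedding $\tau$ and the greatest element at $\bar\tau$. Its centres are $p=\frac12-\lambda_t^\tau$ and $q=-\frac12-\lambda_t^{\bar\tau}$, for any $1<t<n$. So $p-q$ is odd, contradicting \eqref{eq:units}.

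For (iii) we distinguish three cases.

\smallskip
\noindent\textbf{Case 1: $m \geq 4$.} By \eqref{eq:real},
\[\delta(\Pi)-(2n-6) \geq \frac{k(m-4)}{2}+\frac{(m-6)(m-8)}{8} \geq -\frac18,\]
so $\delta(\Pi) \geq 2n-6$. Equality requires $k=0$ and $n=m \leq 8$. If $E=\C$, a twist of the cuspidal representation underlying $\Pi_1$ would then be an algebraic cuspidal representation of $\mathrm{PGL}_a$ over $\Q$ of level one, with $a \geq 2$ and motivic weight at most $n-1 \leq 7$. There is none of motivic weight less than $11$ \cite[Theorem F]{CL}.

\smallskip
\noindent\textbf{Case 2: $m=3$.} One block has infinitesimal character $\{e-u,e,e+u\}$, where $e$ is its exponent, and the others are characters. Each string lies on one side of $e$, and its centre is the exponent of its character. So each of its elements forms an inversion with $e$ and with one of $e \pm u$. Hence $\delta(\Pi) \geq 2k+2=2n-4$.

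\smallskip
\noindent\textbf{Case 3: $m=0$ or $m=2$.} Here \eqref{eq:real} gives $\delta(\Pi) \geq 2n-4$, unless $\Pi$ has exactly two blocks and one is a character $\Pi_i$ of rank $n_i=n-1$ (if $m=0$) or $n_i=n-2$ (if $m=2$). In that case all elements of the string of $\Pi_i$ lie in the same number of inversions, which is $1$ or $2$. If it is $2$, then $\ell \geq 2n-4$.

If it is $1$, the string contains $x_2,\ldots,x_{n-1}$. So the entries $\lambda_t$ along the string are equal, and they are even by hypothesis. By Theorem \ref{thm:filtration}(iii), $E_i$ is an odd power of the determinant. Every unramified Hecke character of $\Q$ is a power of the norm, so $G_{n_i}$ acts on $\Pi_{i,\infty} \otimes E_i$ by $\mathrm{sgn}\circ\det$. By Section \ref{sec:forms} this has no cohomology below degree $n_i$. Hence $\delta(\Pi) \geq \ell+n_i=2n_i \geq 2n-4$.
\end{proof}

\subsection{The Gaussian and Eisenstein integers}\label{sec:gauss}
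Now let $R$ be one of these two rings, so that $w=|R^\times|$ is $4$ or $6$ and the class number is one. For $k \geq 2$, let $\nu_k$ be the number of cuspidal blocks of rank $2$ with infinitesimal character $\{\pm\frac{k-1}{2}\}$ at both embeddings. With matching coefficients, such a block has one-dimensional cohomology in degrees $1$ and $2$ and no other.

\begin{lemma}\label{lem:small}
We have $\nu_3=\nu_4=0$.
\end{lemma}

\begin{proof}
Take $n=2$ and $E=\mathrm{Sym}^j \otimes \overline{\mathrm{Sym}^j}$ with $j=1$ or $2$. There are $\nu_{j+2}$ cuspidal data. There is one pair of characters with $\ell=2$, and by \eqref{eq:units} there is none with $\ell=1$, since $w \nmid j+1$. So Theorem \ref{thm:filtration} gives $\dim H^2(\GL_2(R);E)=\nu_{j+2}+1$.

By Borel--Serre duality \cite{BS}, this group is $(\mathrm{St} \otimes E)_{\GL_2(R)}$, where the Steinberg module $\mathrm{St}$ consists of the divisors of degree zero on $\mathbb P^1(F)$. As $R$ is Euclidean, $\mathrm{St}$ is generated by $[0]-[\infty]$. So the group is a quotient of the part of $E$ which is fixed by the diagonal matrices and negated by the swap of coordinates. As $j<w$, the fixed part has basis $|x|^{2i}|y|^{2(j-i)}$ for $0 \leq i \leq j$. The swap negates a subspace of dimension $1$. Hence $\nu_{j+2}=0$.
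\end{proof}

\begin{proposition}\label{prop:gauss}
Every non-trivial datum for $E=\C$ has $\delta(\Pi) \geq 2n-3$. For $n \geq 4$, the number of data with $\delta(\Pi)=2n-3$ is $\nu_n+1$ if $w \mid n-1$, and $\nu_n$ otherwise. These data are unitary, and each has one-dimensional cohomology in degree $2n-3$.
\end{proposition}

\begin{proof}
First suppose the shape has two parts $(b,n-b)$. If $\Pi$ consists of two characters, then either $\ell=2b(n-b) \geq 2n-2$ or $\ell=b(n-b)$. In the second case the two strings change places between the embeddings. Then \eqref{eq:units} says that $w$ divides $b$ and $n-b$, so $\ell \geq 2n$. Otherwise $\Pi$ is one block of type $(2,b)$, built from a representation counted by $\nu_{b+1}$, and $\delta(\Pi) \geq b^2$. This bound is $2n-3$ for $b=1$ and exceeds $2n-3$ for $b \geq 4$. Lemma \ref{lem:small} excludes $b=2$ and $b=3$.

If the shape has three or more parts, then $\delta(\Pi) \geq 2n-3$ by \eqref{eq:complex}. Suppose equality holds and $n \geq 4$. Then the shape is $(n-2,1,1)$, and Lemma \ref{lem:half} is an equality for all $i<j$. By the proof of that lemma, the bijection $S^\tau \to S^{\bar\tau}$ given on $S_i^\tau$ by $x \mapsto 2e_i-x$ reverses order. So it is $x \mapsto -x$, and all $e_i$ vanish. The character of rank $n-2$ then has centres $p$ and $-p$ with $p \in \{0,\pm1\}$, and \eqref{eq:units} forces $p=0$.

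What remains of $S^\tau$ is $\{\pm\frac{n-1}{2}\}$. It belongs either to one of $\nu_n$ cuspidal blocks, or to the two characters of infinity type $(z/|z|)^{\pm(n-1)}$, which exist exactly when $w \mid n-1$. By Theorem \ref{thm:filtration}(iii), the cohomology of each of these data starts in degree $2n-3$ with dimension one.
\end{proof}

\section{Proofs of Theorem \ref{thm:slope} and Theorem \ref{thm:exact}}

\subsection{Comparison with invariant forms}
Let $U_n^*$ be the cohomology of the complex of $\GL_n(R)$-invariant forms on $Y_n$ modulo the subcomplex $I_n$. For $n \geq 2$ the map $I_n \to I_{n-1}$ is onto, and its kernel vanishes below degree $2n-1$. So for $d \leq 2n-3$ the relative cohomology can be computed from these quotient complexes, and there is an exact sequence
\begin{equation}\label{eq:les}
U_n^{d-1} \lra U_{n-1}^{d-1} \lra H^d(\GL_n(R),\GL_{n-1}(R)) \lra U_n^d.
\end{equation}

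\begin{lemma}\label{lem:U}
We have $U_n^d=0$ for $d \leq 2n-c(R)$.
\end{lemma}

\begin{proof}
Take $E=\C$, and let $\cA_0 \subset \cA$ be the locally constant functions on $X_n$. The map $H^*(\fg_n,K_n;\cA_0) \to H^*(X_n)$ is the direct sum of the Borel maps of the components. So $U_n^*$ is a summand of $H^*(\fg_n,K_n;\cA/\cA_0)$, and is all of it if the class number is one.

The trivial data are $\chi \circ \det$ for the characters $\chi$ of the narrow class group. Those with $\chi_\infty=1$ span $\cA_0$. By Theorem \ref{thm:filtration}(ii), the quotient $\cA/\cA_0$ has a finite filtration whose graded pieces are the remaining $M(\Pi)$. If $\chi_\infty \neq 1$, then $\chi_\infty$ is non-trivial at two or more real places, because $\chi_\infty(-1)=1$. So $\delta(\chi\circ\det) \geq 2n$ by Section \ref{sec:forms}. The non-trivial data have $\delta(\Pi)>2n-c(R)$ by Propositions \ref{prop:estimate} and \ref{prop:gauss}.
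\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
Let $0 \leq d<2n-c(R)$, so that $n \geq 2$. Then $U_{n-1}^{d-1}$ and $U_n^d$ vanish by Lemma \ref{lem:U}. Apply \eqref{eq:les} and dualise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
By Lemma \ref{lem:U} and \eqref{eq:les}, we have $H^{2n-4}(\GL_n(R),\GL_{n-1}(R)) \cong U_{n-1}^{2n-5}$. Apply Proposition \ref{prop:gauss} in rank $n-1 \geq 4$. Non-unitary data have no cohomology in degrees $\leq 2n-5$. So $U_{n-1}^{2n-5}$ is computed by the bottom step of the filtration, and it has the stated dimension.

By Proposition \ref{prop:invariants}, the generator of weight $n-1$ is non-zero in $H^{2n-3}(\GL_n(R))$. It restricts to $\omega_{n-1}$, which is zero in $H^{2n-3}(\GL_{n-1}(R))$. So the relative group in degree $2n-3$ is non-zero.
\end{proof}

\subsection{Optimality}\label{sec:optimal}
Theorem \ref{thm:exact} shows that $c(R)=4$ cannot be lowered for the Gaussian or Eisenstein integers, even for large $n$. We now treat the other claims made in the introduction.

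\begin{example}[The slope]
Let $R$ be any number ring and $i \geq 3$ odd. A generator of weight $i$ vanishes on $\GL_{i-1}(R)$, and by Proposition \ref{prop:invariants} it is non-zero on $\GL_{i+2}(R)$. So $H_{2i-1}(\GL_n(R),\GL_{n-1}(R);\Q) \neq 0$ for some $n$ with $i \leq n \leq i+2$. Hence no slope greater than $2$ is possible.
\end{example}

\begin{example}[The constant for the integers]
Let $n \geq 17$ be odd, and let $\pi$ come from a cuspidal eigenform of weight $n-1$ for $\SL_2(\Z)$. The block of type $(2,2)$ built from $\pi$ has infinitesimal character $\{\pm\frac{n-1}{2},\pm\frac{n-3}{2}\}$. With the trivial character of rank $n-4$ it forms a unitary datum for $E=\C$, with $\ell=2(n-4)$. Each element of the string lies in two inversions, so the character has cohomology in degree $0$. The other block has $(\fg_4,\mathrm{SO}(4))$-cohomology in degree $3$ by Lemma \ref{lem:block}. Its real component is isomorphic to its twist by $\mathrm{sgn}\circ\det$, so it also has $(\fg_4,\mathrm O(4))$-cohomology there.

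Thus the bottom step of $\cA/\cA_0$ has cohomology in degree $2n-5$. No graded piece has any in degree $2n-6$, so $U_n^{2n-5} \neq 0$. By \eqref{eq:les} and Lemma \ref{lem:U}, the group $H_d(\GL_{n+1}(\Z),\GL_n(\Z);\Q)$ is non-zero for $d=2(n+1)-6$.
\end{example}

\begin{example}[The coefficients]
Let $p$ be a prime and $n=p^k$ with $k \geq 1$. Lahtinen--Sprehn \cite{LS} construct a class in $H^d(\GL_n(\F_p);\F_p)$, with $d=2(1-\frac1p)n-1$, which vanishes on $\GL_{n-1}(\F_p)$ and is detected on the regular representation of $(\Z/p)^k$. That representation lifts to $\Z$, so $H_d(\GL_n(\Z),\GL_{n-1}(\Z);\F_p) \neq 0$. Taking $p \nmid N$ shows that $\GL_n(\Z)$ does not have stability of slope $2$ with $\Z[\frac1N]$-coefficients.
\end{example}

\section{Stability with twisted coefficients}

The following theorem contains Theorem \ref{thm:twisted}.

\begin{theorem}\label{thm:general}
Let $R$ be a number ring, and $E$ an irreducible algebraic representation of $\GL_n(F)$ with $\dim E>1$. Then $H^d(\GL_n(R);E) \to H^d(\GL_{n-1}(R);E)$ is zero for all $d$. If $E$ is even, then $H^d(\GL_n(R);E)=0$ for $d<2n-6$.
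\end{theorem}

\begin{proof}
As $\dim E>1$, some $S^\tau$ is not a string, so there are no trivial data. The second claim therefore follows from Theorem \ref{thm:filtration} and Proposition \ref{prop:estimate}.

Suppose the restriction map is non-zero. By Proposition \ref{prop:restriction}, some $\SL_n(F)$-invariant functional $\phi$ on $\widetilde H_n(E)$ is non-zero on $H^*(\GL_n(R);E)$. Let $v$ be a finite place with residue field of order $q_v$, and let $T$ be the spherical Hecke operator of an element of $\SL_n(F_v)$. It preserves the components of $X_n$. By strong approximation, it acts on $H^*(\GL_n(R);E)$ as a sum of $\deg T$ elements of $\SL_n(F)$. So $\phi \circ T=(\deg T)\phi$.

By Theorem \ref{thm:filtration}, some datum $\Pi$ has the eigenvalues $\deg T$ for all such $T$. These operators determine Satake parameters up to a common scalar. So at every finite place the Satake parameters of $\Pi$ are $z_v,z_vq_v,\ldots,z_vq_v^{n-1}$ for some $z_v \in \C^\times$. The absolute values of two Satake parameters of one cuspidal representation have ratio less than $q_v$ \cite[Corollary 2.5]{JS}. Hence all blocks of $\Pi$ are characters, and the cuspidal support of $\Pi$ consists of $n$ Hecke characters. Order these by exponent. Consecutive ones differ by the norm character at every finite place, and hence everywhere. Then every $S^\tau$ is a string, a contradiction.
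\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
If $\lambda$ has $n$ or more rows, then $V(\lambda)_{n-1}=0$ and there is nothing to prove. Otherwise $E=V(\lambda)_n^\vee$ is irreducible with $\dim E>1$. The stabilisation map factors through $H_d(\GL_{n-1}(R);V(\lambda)_n)$, so it is zero by the dual of Theorem \ref{thm:general}. If $\lambda$ has at most $n-2$ rows, then $n \geq 3$ and the second entry of the highest weight of $E$ is zero at every embedding. So $E$ is even, and the vanishing follows from Theorem \ref{thm:general} as well.
\end{proof}

\end{document}
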